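\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Widim}{Widim}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{On the mean dimension of $J$-holomorphic Brody curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,J)$ be any closed almost complex four-manifold. We prove a formula for the mean dimension of its space $\M$ of Brody curves, in terms of the densities of the first Chern class, of critical points and of branch points. For every $J$ on $\CP^2$ tamed by the Fubini--Study form, it becomes
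\[
\dim(\M:\C)=6\rho(\CP^2,J),
\]
where $\rho$ is the maximal energy density. This extends Tsukamoto's formula to the almost complex plane. As a second application, we prove Gromov's conjecture on rational curves in real dimension four: if $J$ is tamed by a symplectic form, or is integrable, then the mean dimension is positive exactly when $X$ contains a $J$-holomorphic sphere.
\end{abstract}
\maketitle

\section{Introduction}

Let $(X,J)$ be a closed manifold with a smooth almost complex structure, and fix a Riemannian metric on $X$. A \emph{Brody curve} is a $J$-holomorphic map $f\colon\C\to X$ with $\|df\|\le1$. These curves form a compact space $\M$ in the compact-open topology, and $\C$ acts on it by $(a\cdot f)(z)=f(z+a)$. Gromov \cite{Gro99} introduced the mean dimension $\dim(\M:\C)$, which counts the real parameters of such a curve per unit area, and asked how it reflects the geometry of $X$.

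There are two main answers in the integrable case. Completing his work with Matsuo \cite{MT15}, Tsukamoto \cite{Tsu18} proved that for the standard $\CP^n$ the mean dimension is $2(n+1)\rho$, where
\[
\rho=\sup_{f\in\M}\ \limsup_{R\to\infty}\frac1{\pi R^2}\int_{|z|<R}f^*\omega_{\rm FS}
\]
and lines have area one. Very recently Liu, Wang and Wu \cite{LWW26} proved Gromov's conjecture \cite[0.6.3]{Gro99} that a projective manifold has positive mean dimension if and only if it contains a rational curve. This statement fails for some compact complex threefolds \cite[Proposition 6.2]{Tsu09}.

In the almost complex setting, the energy of Brody curves in a tamed $\CP^2$ was studied by Gaussier--Tsukamoto \cite{GT}. Huynh--Chen \cite{HC26} extended to these curves the Second Main Theorem of Da Costa--Duval \cite{DD13}, and Gournay \cite{Gou10} constructed families of pseudoholomorphic cylinders of positive mean dimension. We know of no counterpart in the literature of either answer above. Their proofs use homogeneous coordinates and algebraic foliations respectively, and neither tool exists for a general $J$.

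The first purpose of this paper is to compute the mean dimension of every closed almost complex four-manifold. For a nonconstant curve $f$, let $m_p$ be the order of vanishing of $f-f(p)$ at $p$. The point $p$ is \emph{critical} if $m_p\ge2$. A critical point is a \emph{branch point} if near it $f=u\circ h$, with $h$ holomorphic and $u$ an embedded $J$-holomorphic disc. Thus the cusp of $(z^2,z^3)$ is critical but is not a branch point. Let $\E$ be the set of ergodic invariant probability measures on $\M$ which give no mass to constant curves. For $\mu\in\E$, let $c(\mu)$, $r(\mu)$, $b(\mu)$ be the almost sure limits, after division by $\pi R^2$, of
\[
\int_{|z|<R}f^*c_1(X,J),\qquad\sum_{|p|<R}(m_p-1),\qquad\#\{\text{branch points in }|z|<R\}.
\]
We shall see that $c-r$ is the mean degree of the normal bundle.

\begin{thm}\label{main}
For every closed almost complex four-manifold $(X,J)$ and every Riemannian metric,
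\[
\dim(\M:\C)=2\sup_{\mu\in\E}\Bigl(\max\{c(\mu)-r(\mu),0\}+b(\mu)\Bigr),
\]
where the supremum of the empty set is $0$. Moreover $\dim(\M:\C)\ge2c(\mu)$ whenever $c(\mu)>r(\mu)$.
\end{thm}

No taming, genericity or transversality is assumed. Our second purpose is to deduce the four-dimensional almost complex versions of both answers.

\begin{thm}\label{plane}
For every smooth almost complex structure $J$ on $\CP^2$ tamed by $\omega_{\rm FS}$,
\[
\dim(\M:\C)=6\rho(\CP^2,J).
\]
\end{thm}

\begin{thm}\label{gromov}
Let $(X,J)$ be a closed almost complex four-manifold, with $J$ either tamed by a symplectic form or integrable. Then $\dim(\M:\C)>0$ if and only if there is a nonconstant $J$-holomorphic map $\CP^1\to X$.
\end{thm}

We now describe the proofs. For the upper bound we follow the approach through invariant measures of \cite{LT19,Tsu23,Tsu24}. As in \cite{LWW26}, we study the entropy of quantized samples by taking limits of normalized differences of curves. The difficulty is that each cusp contributes a tangential solution of the linearized equation, which Jensen's formula does not see. We show that these solutions never arise between typical curves. This is an analogue for smooth $J$ of a lemma of Arbarello--Cornalba \cite{AC81}.

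For the lower bound, the linearized operator need not be uniformly surjective. We therefore let the conformal structure of the source vary, and solve the equation with Gaussian weights centred at the points where the curve behaves well. Uniformizing the new structure could destroy the bound on the derivative, because the Beurling transform is unbounded on $L^\infty$. We prevent this by switching off a small proportion of the parameters, in the spirit of Kislyakov's correction theorem \cite{Kis95}. A fixed point argument, related to Stesin's computation of Alexandrov widths \cite{Ste75}, shows that little dimension is lost.

\medskip
\noindent\emph{Organization of the paper.} Section~\ref{s2} contains the value distribution theory that we need. Section~\ref{s3} proves the upper bound, and Section~\ref{s4} gives a criterion for lower bounds. Theorem~\ref{main} is completed in Section~\ref{s5} and applied in Section~\ref{s6}.

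\medskip
\noindent\emph{Notation and conventions.} We embed $X$ in some $\R^\nu$ and fix an auxiliary Hermitian metric and connection. We write $\db_Jg=\frac12(g_x+Jg_y)$, $\partial_Jg=\frac12(g_x-Jg_y)$ and $f'=f_x$. Discs are denoted by $\D(a,R)$ and $\D_R=\D(0,R)$, and $M_R$ is the mean over $\partial\D_R$. The letter $C$ denotes varying constants. The number $\Widim_\eps$ is the least dimension of a finite polyhedron receiving a continuous map whose fibres have diameter $<\eps$, and
\[
\dim(\M:\C)=\lim_{\eps\to0}\lim_{n\to\infty}n^{-2}\Widim_\eps\bigl(\M,\ \sup\nolimits_{[0,n]^2}|f-g|\bigr).
\]
We write $\delta(\mu)=\max\{c-r,0\}+b$ and $\delta^*=\sup_{\E}\delta$.

\section{Value distribution theory and normal bundles of $J$-Brody curves}\label{s2}

We first recall some local facts \cite{MS12}. Derivatives of every order are uniformly bounded on $\M$, and uniform convergence of $J$-holomorphic maps implies $C^\infty_{\rm loc}$ convergence. The difference of two curves of $\M$ solves a linear elliptic system with uniformly smooth coefficients, so
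\begin{equation}\label{cauchy}
|\nabla^j(f-g)(z)|\le C_j\sup_{\D(z,1)}|f-g|.
\end{equation}
By Micallef--White \cite{MW95}, \cite[Appendix E]{MS12}, a nonconstant germ has the form $(t^m,P(t))$, with $P=O(t^{m+1})$ a polynomial, in suitable $C^1$ coordinates. It factors as $u\circ h$ with $h$ holomorphic and $u$ an injective $J$-holomorphic germ. Two injective germs through a point either differ by a reparametrization or meet only there.

Let $f\in\M$ be nonconstant and $E=f^*TX$. Write the linearization of $\db_J$ at $f$ as $D_f=\db+A$, where $\db$ is complex linear and $A$ is an antilinear endomorphism. Then $\db$ makes $E$ a holomorphic bundle. Its curvature and $A$ are uniformly bounded with all their derivatives. Differentiating reparametrizations gives
\[
D_f(vf')=(\db v)f'
\]
for every complex function $v$. Hence $f'$ is a holomorphic section, vanishing to order $m_p-1$ at $p$, and $A$ vanishes on the holomorphic line subbundle $T$ which it generates. So $D_f$ induces an operator $\db+A^N$ on the \emph{normal bundle} $N=E/T$, with $A^N$ bounded, as in \cite{HLS97,IS99}. We write $\xi^N$ for the class of $\xi$ in $N$.

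We identify two-forms on $\C$ with functions. The Chern forms of the subbundle and the quotient satisfy $c_1(T)\le C$ and $c_1(N)\ge-C$. Their sum is $f^*c_1(X,J)$ plus the differential of a bounded form. With $\Ram_f=\sum(m_p-1)\delta_p$, we have
\begin{equation}\label{PL}
\tfrac1{2\pi}\Delta\log|f'|=\Ram_f-c_1(T).
\end{equation}

A measure $\lambda$ on $\C$ has \emph{density} $\theta$ if $R^{-2}\lambda(R\,\cdot)$ tends vaguely to $\theta$ times Lebesgue measure. Let $\mu\in\E$. By the ergodic theorem, a measure which is bounded below and is attached equivariantly to $f$ almost surely has a density, possibly infinite, equal to its expected mass on a unit square. Define $[\mu]\in H_2(X;\R)$ by letting $\langle\alpha,[\mu]\rangle$ be the density of $f^*\alpha$, for closed $\alpha$.

If $B$ is a bounded measurable function on $\C$, convolution with the Cauchy kernel, corrected by two Taylor terms, gives a continuous $\vartheta$ with
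\begin{equation}\label{sim}
\db\vartheta=B,\qquad|\vartheta(z)|\le C\|B\|_\infty(1+|z|)\log(2+|z|).
\end{equation}
As in \cite{HC26}, this makes zero order perturbations negligible on the quadratic scale.

\begin{lem}\label{jensen}
Let $\sigma\not\equiv0$ be a bounded locally Lipschitz section of a holomorphic Hermitian line bundle on $\C$, with $|\db\sigma|\le C|\sigma|$. If the Chern form is bounded below and has density $\theta$, then the zeros of $\sigma$ are isolated and $\liminf\#\{\text{zeros in }\D_R\}/\pi R^2\le\theta$.
\end{lem}
\begin{proof}
Apply \eqref{sim} to $B=\db\sigma/\sigma$, with $B=0$ where $\sigma=0$. Then $e^{-\vartheta}\sigma$ is holomorphic and the logarithm of its norm is at most $O(|z|\log|z|)$. Jensen's formula concludes.
\end{proof}

\begin{lem}\label{degree}
Let $\mu\in\E$. Then $r(\mu)\le C$, and for almost every $f$ we have $M_R(\log|f'|)=o(R^2)$, the measure $\Delta\log|f'|$ has density $0$, and $c_1(N)$ has density $c(\mu)-r(\mu)$.
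\end{lem}
\begin{proof}
By \eqref{PL}, $\log|f'|+C|z|^2$ is subharmonic. It has at most quadratic growth, so its Riesz measure has mass $O(R^2)$ on $\D_R$. Thus $\Ram_f$ and $C-c_1(T)$ have densities bounded independently of $\mu$.

The density of the set $\{|f'|<t\}$ tends to $0$ with $t$. So $R^{-2}\log|f'(Rz)|\to0$ locally in measure. By compactness of subharmonic functions it converges in $L^1_{\rm loc}$, together with its circular means and its Laplacian. By \eqref{PL}, $c_1(T)$ has density $r(\mu)$.
\end{proof}

Next comes the First Main Theorem for a possibly singular target; compare \cite[Section 2]{HC26} for lines and \cite{Cat24} for positivity of intersections with currents.

\begin{lem}\label{fmt}
Let $\mu\in\E$. For almost every $f$ and every compact irreducible $J$-curve $Z$ not containing $f(\C)$, the lower density of $f^{-1}(Z)$ is at most $Z\cdot[\mu]$. In particular $Z\cdot[\mu]\ge0$.
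\end{lem}
\begin{proof}
Near a point of $Z$ choose smooth complex valued coordinates $(x,y)$ such that each disc $\{x=\text{const}\}$ is $J$-holomorphic with holomorphic coordinate $y$ \cite[Lemma 5.4]{Tau96}. Take $\{x=0\}$ transverse to all branches of $Z$. Over $x\ne0$, the curve $Z$ is locally a union of graphs $y=y_j(x)$ with uniformly bounded gradients. Put
\[
W=\prod_j(y-y_j(x)).
\]
This function is Lipschitz, and is holomorphic on $\{x=0\}$. The form $d(y-y_j)$ is independent of $y$. It is complex linear at $(x,y_j(x))$, since its kernel is a complex line and it is complex linear on a transverse one. Hence $|\db_J(y-y_j)|\le C|y-y_j|$, and $|\db_JW|\le C|W|$ off $\{x=0\}$.

Cover $X$ by finitely many such charts, each singular point lying in only one, and by $X\setminus Z$ with $W=1$. Near a smooth point of $Z$, two functions $W$ have complex proportional differentials along $Z$, so their ratio is Lipschitz and nonvanishing. They therefore define a Lipschitz section of a line bundle, which we identify with a smooth bundle. Its Chern class is dual to $Z$. Choose a unitary connection, pull back by $f$, and apply Lemma~\ref{jensen}.
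\end{proof}

\begin{lem}\label{branch}
If $b(\mu)>0$, then almost every $f$ has the form $u\circ h$, where $u\colon\CP^1\to X$ is $J$-holomorphic, $h\colon\C\to\CP^1$ has bounded derivative, and $dh$ vanishes at the branch points of $f$.
\end{lem}
\begin{proof}
By the local facts above, injective $J$-holomorphic germs modulo reparametrization form a Hausdorff Riemann surface, and $f$ lifts holomorphically to one of its components. Passing to the universal cover, we get $f=u\circ h$, where $u$ is locally injective and defined on $\CP^1$ or on $\C$. Every branch point of $f$ is critical for $h$.

The spherical derivative of $h$ is bounded. Otherwise Zalcman rescaling would give a nonconstant $h_\infty$ with $u\circ h_\infty$ constant. If $u$ were defined on $\C$, then $h$ would be an entire function with bounded spherical derivative, hence of exponential type by Clunie--Hayman \cite{CH66}. Then $h'$ would have $O(R)$ zeros in $\D_R$, contradicting $b(\mu)>0$.
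\end{proof}

\section{Singular points and the entropy estimate}\label{s3}

Let $p$ be a critical point of $f$ of multiplicity $m$, and translate it to $0$. As $F$ ranges over complex valued polynomials on $\R^\nu$, the initial forms of the Taylor series of $F\circ f$ span a graded algebra $\mathcal G\subset\C[z,\bar z]$. It contains $z^m$ and has no element of degree strictly between $0$ and $m$. Let $\rk_K(f,p)$ be the dimension of the space of these Taylor series modulo $O(|z|^K)$.

A solution of $D_f\xi=0$ is \emph{admissible at $p$} if, whenever $F\circ f=O(|z|^K)$, there is a polynomial $\tilde F$ with
\[
dF(\xi)+\tilde F\circ f=O(|z|^{K-1}).
\]
These are linear conditions, each involving a finite jet of $\xi$.

\begin{lem}\label{cusp}
\leavevmode
\begin{enumerate}
\item[(a)] The point $p$ is a branch point if and only if $\mathcal G\subset\C[z^m,\bar z^m]$.
\item[(b)] If $vf'$ is admissible at $p$, with $v$ meromorphic and having a pole at $p$, then $p$ is a branch point and the pole has order $m-1$.
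\item[(c)] Let $f_j,g_j\to f$ in $\M$, $\eps_j\to0$ and $(g_j-f_j)/\eps_j\to\xi$ in $C^\infty_{\rm loc}$. Suppose that for each $K$ and large $j$, both $f_j$ and $g_j$ have critical points of multiplicity $m$, tending to $p$, at which $\rk_K$ equals $\rk_K(f,p)$. Then $\xi$ is admissible at $p$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The direct implication is clear. Conversely, choose an affine function $x$ with $x\circ f=z^m(1+O(|z|))$. Subtracting initial forms repeatedly, we find for each $K$ a real polynomial map $P_K$ with $f=P_K(x\circ f)+O(|z|^K)$. For small $z$, a degree argument gives $m$ points $z_l=e^{2\pi il/m}z(1+O(|z|))$ at which $x\circ f$ equals $x\circ f(z)$. Thus $f(z_l)-f(z)=O(|z|^K)$ for every $K$.

In the Micallef--White coordinates, the corresponding points $t_l$ are at mutual distance at least $|t|/C$, and $t_l^m-t^m$ and $P(t_l)-P(t)$ vanish to infinite order. Hence $P(\zeta t)=P(t)$ for every $m$-th root of unity $\zeta$. So $f$ is locally $m$-to-one, and its injective factor is an immersion.

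(b) Write $v=az^{-l}+\cdots$ with $a\ne0$ and $1\le l\le m-1$. Put $\mathcal D=az^{-l}\partial+\bar a\bar z^{-l}\db$. If $F\circ f$ has initial form $P$ of degree $K$, then
\[
dF(vf')=\mathcal DP+O(|z|^{K-l}).
\]
Since $K-1\ge K-l$, admissibility shows that $\mathcal DP\in\mathcal G$. So $\mathcal G$ is stable under $\mathcal D$, and $P=z^m$ gives $l=m-1$.

Suppose that a homogeneous $P\in\mathcal G$ contains a monomial $z^i\bar z^j$ with $m\nmid i$, and take $i$ minimal in its class modulo $m$. The coefficient of $z^{i-nm}\bar z^j$ in $\mathcal D^nP$ is that of $z^i\bar z^j$ in $P$ multiplied by $a^ni(i-m)\cdots(i-(n-1)m)\ne0$. For large $n$ this is impossible, as $\mathcal D^nP$ is a polynomial. The same applies to $j$, and (a) concludes.

(c) Fix $F$ and $K$ as in the definition, and let $p_j,q_j$ be the critical points. The map $z\mapsto\partial_x^{m-1}f(z)$ is an immersion at $p$, and $\partial_x^{m-1}f_j(p_j)=\partial_x^{m-1}g_j(q_j)=0$. Hence $q_j-p_j=O(\eps_j)$, and we may assume $(q_j-p_j)/\eps_j\to w$.

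On polynomials of degree at most $\max(K,\deg F)$, let $I_j$, $I_j'$, $I$ be the linear maps giving the Taylor series modulo $O(|z|^K)$ of the compositions with $f_j(p_j+\cdot)$, $g_j(q_j+\cdot)$, $f$. They have the same rank, and $I_j,I_j'\to I$. So their kernels and images converge. Choose $F_j\in\ker I_j$ tending to $F$. Then $I_j'F_j/\eps_j=(I_j'-I_j)F_j/\eps_j$ tends to the jet of $dF(\xi+wf')$, which therefore lies in the image of $I$. Finally $dF(wf')=O(|z|^{K-1})$.
\end{proof}

Part (a) shows in particular that being a branch point is a Borel condition.

Let $H_f$ be the Banach space of bounded solutions of $D_f\xi=0$ which are admissible at every critical point. For constant $f$ we put $H_f=T_{f(0)}X$. By \eqref{cauchy} we can fix a lattice $\Lambda_0=j_0^{-1}\Z^2$, $j_0\in\mathbb N$, such that
\begin{equation}\label{sample}
\sup_\C|f-g|\le2\sup_{\Lambda_0}|f-g|\qquad(f,g\in\M).
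\end{equation}
Put $F_n=\Lambda_0\cap[0,n)^2$. For $0<\kappa<1$, let $\mathcal N_n(f,\kappa)$ be the largest number of elements in the unit ball of $H_f$ whose restrictions to $F_n$ are at mutual uniform distance at least $\kappa$. This function of $f$, and the function $w$ below, are universally measurable, because their superlevel sets are projections of Borel sets.

\begin{lem}\label{count}
For every invariant probability measure $\mu$,
\[
\limsup_{n\to\infty}n^{-2}\int\log\mathcal N_n(f,\kappa)\,d\mu\le2\delta^*\log(18/\kappa).
\]
\end{lem}
\begin{proof}
The integrands $n^{-2}\log\mathcal N_n$ are uniformly bounded. By ergodic decomposition and Fatou's lemma we may assume that $\mu$ is ergodic. Constant curves contribute nothing, so let $\mu\in\E$. Choose lattices $\Lambda,\Lambda'\subset\mathbb Q^2$ of densities $\theta>\max\{c-r,0\}$ and $\theta'>0$. Consider the conditions
\begin{equation}\label{cond}
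\xi^N=0\text{ on }\Lambda,\qquad\xi=0\text{ on }\Lambda',\qquad\xi\perp T\text{ at every branch point}.
\end{equation}

For almost every $f$, they force $\xi\in H_f$ to vanish. Indeed, $\xi^N\equiv0$ by Lemmas~\ref{jensen} and~\ref{degree}. So $\xi=vf'$ with $v$ meromorphic, and $v$ is entire by Lemma~\ref{cusp}(b) and the third condition. By Lemma~\ref{degree}, $M_R(\log|v|)\le o(R^2)$. Almost surely $\Lambda'$ contains no critical point, so $v$ vanishes on $\Lambda'$. Jensen's formula gives $v\equiv0$. The same holds for the finitely many translates of $(\Lambda,\Lambda')$ by $\Lambda_0$.

Put $\kappa'=\kappa/6$. By normality of bounded solutions, there is a least integer $w(f)$ such that, for each of these translates, the conditions \eqref{cond} in $\D_{w(f)}$ imply $|\xi(0)|\le\kappa'\|\xi\|$.

Fix $w_0$. Define $H'\subset H_f$ by imposing \eqref{cond} within distance $w_0$ of $[0,n]^2$, and $\xi(\lambda)=0$ at each $\lambda\in F_n$ with $w(\lambda\cdot f)>w_0$. Then $|\xi|\le\kappa'\|\xi\|$ on $F_n$ for all $\xi\in H'$. The real codimension $\ell$ of $H'$ has expectation at most
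\[
\bigl(2\theta+4\theta'+2b(\mu)+4j_0^2\,\mu\{w>w_0\}+o(1)\bigr)n^2.
\]
The unit ball of $H_f/H'$ is covered by $(3/\kappa')^\ell$ open balls of radius $\kappa'$. Two elements of the unit ball of $H_f$ lying over the same ball differ by less than $6\kappa'$ on $F_n$. Hence $\mathcal N_n\le(18/\kappa)^\ell$. Let $n\to\infty$, then $w_0\to\infty$, $\theta'\to0$ and $\theta\to\max\{c-r,0\}$.
\end{proof}

\begin{pro}\label{upper}
We have $\dim(\M:\C)\le2\delta^*$.
\end{pro}
\begin{proof}
We use Tsukamoto's inequality \cite[Theorem 1.3]{Tsu23}: for a continuous action of $\R^2$ on a compact metric space,
\[
\text{mean dimension}\ \le\ \sup_{\mu\text{ invariant}}\ \liminf_{\eps\to0}\frac{\mathsf R_\mu(\eps)}{\log(1/\eps)}.
\]
Here $\mathsf R_\mu(\eps)$ is the rate distortion function, the least mutual information per unit area needed to describe a $\mu$-random orbit with mean error less than $\eps$. We take the metric $\sup_{[0,1]^2}|f-g|$, which is compatible with the topology by unique continuation.

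Fix an invariant $\mu$ and an integer $1/\kappa\ge2$. Let $\mathcal P_j$ be the partition of $\M$ according to the grid cube of side $\kappa^j$ containing $f(0)$. Write $\mathcal P_j^F$ for the join of its translates by $F$, and put $h_j=\lim n^{-2}H(\mathcal P_j^{F_n})$. By \eqref{sample} and compactness, the atom of $\mathcal P_j^{F_n}$ determines $f$ up to $C\kappa^j$ on $[0,n]^2$, outside a boundary layer of width independent of $n$. Hence $\mathsf R_\mu(C\kappa^j)\le h_j$. The standard conditional entropy inequality for the action of $n\Z^2$ gives, for every $n$,
\begin{equation}\label{incr}
h_{j+1}-h_j\le n^{-2}H\bigl(\mathcal P_{j+1}^{F_n}\,\big|\,\mathcal P_j^{\Lambda_0}\bigr).
\end{equation}

Fix $n$ and put $\kappa_1=\kappa/(2\sqrt\nu)$. By Lusin's theorem, there is a compact set $Y$ of measure close to $1$ on which the following functions are continuous: $\mathcal N_n(\cdot,\kappa_1)$, and the indicators of the countably many events that a given rational disc contains a critical point with given multiplicity and given $\rk_K$.

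We claim that for large $j$ and every $f\in Y$, the intersection of $Y$ with the atom of $\mathcal P_j^{\Lambda_0}$ through $f$ meets at most $2^{\nu|F_n|}\mathcal N_n(f,\kappa_1)$ atoms of $\mathcal P_{j+1}^{F_n}$. Otherwise there are counterexamples $f_j\to f\in Y$, with $\mathcal N_n(f_j,\kappa_1)=\mathcal N_n(f,\kappa_1)=:\mathcal N$. Sorting cubes by parity, we find $\mathcal N+1$ curves $g_j\in Y$ in the atom of $f_j$ which are $\kappa^{j+1}$-separated on $F_n$. By \eqref{sample} and \eqref{cauchy}, along a subsequence the maps $(g_j-f_j)/(2\sqrt\nu\,\kappa^j)$ converge to solutions of $D_f\xi=0$ of norm at most $1$. These are admissible, by the choice of $Y$ and Lemma~\ref{cusp}(c), and they are $\kappa_1$-separated on $F_n$. This contradicts the definition of $\mathcal N$.

For large $j$, the conditional entropy in \eqref{incr} is therefore at most
\[
\log2+\nu|F_n|\log2+\int\log\mathcal N_n(f,\kappa_1)\,d\mu+(1-\mu(Y))\,\nu|F_n|\log(1/\kappa).
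\]
Let $\mu(Y)\to1$ and then $n\to\infty$. Lemma~\ref{count} gives $\limsup(h_{j+1}-h_j)\le2\delta^*\log(1/\kappa)+C$, with $C$ independent of $\kappa$. So $\liminf\mathsf R_\mu(\eps)/\log(1/\eps)\le2\delta^*+C/\log(1/\kappa)$, and we let $\kappa\to0$.
\end{proof}

\section{Beltrami coefficients and the correction lemma}\label{s4}

Let $S$ be the Beurling transform, with kernel $-1/\pi z^2$, and put $\|u\|_*=\sup_z\|u\|_{L^2(\D(z,1))}$. For $0<\eta<1/2$ let
\[
\Theta=\Bigl\{t\in[0,1]^k:\sum(1-t_i)\le\eta k\Bigr\}.
\]

\begin{lem}\label{correct}
Let $z_1,\dots,z_k\in\C$, with at most $C_0$ of them in any unit disc, and suppose that $\|u_i\|_{L^2(\D(z,1))}\le C_0e^{-|z-z_i|}$ for all $z$. Then there is $t\in\Theta$ with $\|S\sum t_iu_i\|_*\le B$, where $B$ depends only on $C_0$ and $\eta$.
\end{lem}
\begin{proof}
Let $S_1$ be the operator obtained by cutting off the kernel of $S$ smoothly and radially near $0$. The difference $S-S_1$ is bounded on $L^2$ and has compactly supported kernel, so it is bounded for $\|\cdot\|_*$. It suffices to bound $S_1\sum t_iu_i$ in $L^\infty$. By the minimax theorem, we may let $t$ depend on a test function $g$ with $\|g\|_1\le1$. We must then bound $\sum t_ia_i$, where $a_i=\int u_i\,S_1g$.

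For $l\in\Z^2$, let $b_l$ be the supremum of $|S_1g|$ on $l+[0,1]^2$. It exceeds the infimum by at most $C\int|g(z)|(1+|z-l|)^{-3}dA$, which is summable in $l$. The weak $(1,1)$ inequality thus gives $\#\{l:b_l>x\}\le C/x$. Hence the sum of $\sqrt{b_l}$ over $k$ indices, with bounded repetition, is at most $C\sqrt k$.

With $[z_i]$ the integer part, $|a_i|\le C\sum_le^{-|l|}b_{[z_i]+l}$. Therefore $\sum\sqrt{|a_i|}\le C_1\sqrt k$. Put $t_i=0$ if $|a_i|>C_1^2/(\eta^2k)$, and $t_i=1$ otherwise. Then $t\in\Theta$ and $\sum t_i|a_i|\le C_1^2/\eta^2$.
\end{proof}

Below, $|y|$ is the maximum norm on $\R^k$.

\begin{pro}\label{criterion}
Let $D>0$. Suppose that for arbitrarily large $n$ there are a curve $f\in\M$, points $z_1,\dots,z_k\in[0,n]^2$ with $k\ge Dn^2$ and at most $C$ in any unit disc, and sections $\xi_1,\dots,\xi_k$ of $f^*TX$. Suppose also that for $|y|\le\eps_0$ there are Lipschitz maps $g_y\colon\C\to X$ and functions $\beta_i(y)\in L^\infty(\C)$, continuous in $y$ for the uniform norms. Put $\xi_y=\sum y_i\xi_i$, $\beta_y=\sum y_i\beta_i(y)$ and $Q=[-1,n+1]^2$, and assume:
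\begin{enumerate}
\item[(i)] $\db_Jg_y=\beta_y\partial_Jg_y$, and $|\beta_i(y)(z)|\le Ce^{-|z-z_i|}$;
\item[(ii)] $|\xi_y|+\operatorname{Lip}(g_y-f)\le C|y|$, and $|g_y-f-\xi_y|\le C|y|^2$;
\item[(iii)] for all $y\in\R^k$, all $\tau>0$ and all continuous $v\colon Q\to\C$,
\[
|y|\le\tau\sup_Q|v|+C(\tau)\sup_Q|\xi_y-vf'|.
\]
\end{enumerate}
If $C$, $C(\tau)$ and $\eps_0$ are independent of $n$, then $\dim(\M:\C)\ge D$.
\end{pro}
\begin{proof}
Fix $\eta$. Let $B$ be given by Lemma~\ref{correct} for a sufficiently large constant $C_0$, and take $\eps$ small, with $B\eps\le1$. Constants may now depend on $\eta$, but not on $n$ or $\eps$.

For $|y|\le\eps$ we have $\beta_y=O(\eps)$, and $\omega=\beta_y(1+S\omega)$ has a unique solution $\omega_y\in L^2$. There is a quasiconformal homeomorphism $\varphi_y$ of $\C$ with
\[
\varphi_y(0)=0,\qquad\db\varphi_y=\omega_y,\qquad\partial\varphi_y=1+S\omega_y,
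\]
and it depends continuously on $y$. This is the usual solution of the Beltrami equation \cite{AIM09}, with compact support removed by truncating $\beta_y$. Consider the compact set
\[
Y=\{y:|y|\le\eps,\ \|S\omega_y\|_*\le B\eps\}.
\]

\smallskip
\emph{The set $Y$ is wide.} We show that $k_0:=\Widim_{\eps/4}(Y)\ge(1-2\eta)k$. A partition of unity gives a continuous map $\Phi\colon Y\to\R^k$ with $|\Phi(y)-y|<\eps/2$, whose image lies in finitely many simplices of dimension at most $k_0$. After a small generic translation, each $\Phi(y)$ has at most $k_0$ zero coordinates. Extend $\Phi$ continuously to $[-\eps,\eps]^k$.

Let $\Omega=\{\omega\in L^2:\|\omega\|_2\le C_2k,\ \|S\omega\|_*\le B\eps\}$, with $C_2$ large. It is convex and weakly compact. For $(x,t,\omega)\in[-1,1]^k\times\Theta\times\Omega$, put $y=(\eps t_ix_i)_i$. Assign to this triple the set of all $(x',t',\omega')$ in the same product such that
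\[
x_i'=-\operatorname{sign}\Phi_i(y)\ \text{ if }\Phi_i(y)\ne0,\qquad\omega'=\eps\sum t_i'x_i\beta_i(y)(1+S\omega).
\]
This set is convex. It is nonempty by Lemma~\ref{correct}, since $\|1+S\omega\|_*\le3$. The graph of the correspondence is closed, so the Kakutani--Fan--Glicksberg theorem gives a fixed point.

At this point $\omega=\omega_y$, so $y\in Y$. If $\Phi_i(y)\ne0$, then $|\Phi_i(y)-y_i|\ge\eps t_i$, and hence $t_i<1/2$. As $t\in\Theta$, we get $(k-k_0)/2\le\eta k$.

\smallskip
\emph{Points of $Y$ give Brody curves.} For $y\in Y$, the function $u=\varphi_y-\mathrm{id}$ satisfies $\|\nabla u\|_*\le C\eps$ and $\db u-\beta_y\partial u=\beta_y$. The interior $L^4$ estimate and Morrey's inequality give
\begin{equation}\label{coarse}
|u(z)-u(z')|\le C\eps(1+|z-z'|).
\end{equation}
By (i), $G_y=g_y\circ\varphi_y^{-1}$ is $J$-holomorphic. By (ii) and \eqref{coarse}, for every $z_0$ the map $G_y(\varphi_y(z_0)+\cdot)$ is within $C\eps$ of $f(z_0+\cdot)$ on $\D_1$. For small $\eps$, elliptic regularity gives $\|dG_y\|\le1+\eta$. The space $\M'$ of curves satisfying this bound has mean dimension $(1+\eta)^2\dim(\M:\C)$, by rescaling.

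\smallskip
\emph{These curves separate the parameters.} Let $Q'=[-\eta n,n+\eta n]^2$. It contains $\varphi_y(Q)$ for small $\eps$ and large $n$. Suppose that $y,y'\in Y$, that $\varphi_y=\varphi_{y'}$ on $\eta^{-1}\Z^2\cap[0,n]^2$, and that $|G_y-G_{y'}|<\eps^2$ on $Q'$. By \eqref{coarse}, $v=\varphi_{y'}^{-1}\circ\varphi_y-\mathrm{id}$ is $O(\eps)$ on $Q$. There (ii) gives
\[
g_y=g_{y'}\circ(\mathrm{id}+v)+O(\eps^2)=g_{y'}+vf'+O(\eps^2),
\]
so $\xi_{y-y'}-vf'=O(\eps^2)$. By (iii), $|y-y'|\le C\tau\eps+C\,C(\tau)\eps^2$. This is less than $\eps/5$ if we choose first $\tau$ and then $\eps$ small. Consequently
\[
(1-2\eta)k\le\Widim_{\eps^2}\bigl(\M',\sup\nolimits_{Q'}|f-g|\bigr)+2(\eta n+1)^2.
\]
Divide by $n^2$, and let $n\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

Let $\mu\in\E$. We shall verify the hypotheses of Proposition~\ref{criterion} for every $D<2c(\mu)$ if $c(\mu)>r(\mu)$, and for every $D<2b(\mu)$ in general.

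For small $s>0$, call a critical point $p$ \emph{regular} if
\[
m_p\le1/s\qquad\text{and}\qquad|f'(z)|\ge s|z-p|^{m_p-1}\ \text{ on }\D(p,3s).
\]
Each critical point is regular for $s$ small enough. So the part of $\Ram_f$ carried by irregular points has a density $r_s$ which tends to $0$ with $s$. A regular point is at distance at least $3s$ from all other critical points. On $\D(p,2s)$, the holomorphic section $f_p=f'/(z-p)^{m_p-1}$ is bounded below and has bounded derivatives. Fix a cutoff function $0\le\chi\le1$, equal to $1$ on $\D_{s/2}$ and supported in $\D_s$, and put $\chi_p=\chi(\cdot-p)$. Constants may depend on $s$.

\subsection*{Step 1: The linear equation with Gaussian weights}
Assume $c>r$. Fix a square lattice $\Lambda$ of density $\theta<c-r$, and take $s$ so small that $c-r-8r_s>\theta$. Define
\[
\gamma=|f'|\prod_{p\text{ regular}}|z-p|^{-(m_p-1)\chi_p}.
\]
This function is uniformly bounded and Lipschitz, and it vanishes only at irregular critical points. For $\gamma(z)>0$ let $U_z=\D(z,c_0\gamma(z))$, with $c_0$ so small that the radius is at most $s/10$ and $\gamma$ is comparable to $\gamma(z)$ on the doubled disc $2U_z$. On $2U_z$, the splitting $E=T\oplus T^\perp$ has $j$-th derivatives $O(\gamma(z)^{-j})$.

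For a pair $w=(\xi,\beta)$, consisting of a section of $E$ and a function, and for a section $e$ of $E$, put
\[
\mathcal Lw=D_f\xi-\beta f',\qquad|w|_z=\|\xi\|_{C^{1,1/2}(U_z)}+\|\beta\|_{C^{1/2}(U_z)},\qquad|e|_z=\|e\|_{C^{1/2}(U_z)}.
\]
If $|w|_z=O(\gamma^4)$, then $w$ extends by zero over the zeros of $\gamma$, with $\xi$ of class $C^1$ and $\beta$ continuous.

\begin{lem}\label{linear}
There are $a>0$ and an almost everywhere finite measurable function $K(f)$ with the following properties.
\begin{enumerate}
\item[(a)] The operator $\mathcal L$ has a linear right inverse $\mathcal R_0$ such that $|e|_z\le\gamma^8e^{-5a|z|^2}$ for all $z$ implies $|\mathcal R_0e|_z\le K\gamma^4e^{-4a|z|^2}$ for all $z$.
\item[(b)] Each unit vector of $N_0$ is the value $\xi^N(0)$ of a solution of $\mathcal Lw=0$ such that $\xi^N=0$ on $\Lambda\setminus\{0\}$ and $|w|_z\le K\gamma^4e^{-4a|z|^2}$.
\end{enumerate}
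\end{lem}
\begin{proof}
\emph{The weight.} By Lemma~\ref{degree}, $\Delta\log\gamma$ has density $0$. So $\frac1{2\pi}\Delta\log\gamma$ is the irregular part of $\Ram_f$ plus a function $q_\gamma\ge-C$ of density $-r_s$. For a large constant $M$, the bounded function $q=\min\{c_1(N)+8q_\gamma,M\}$ has density $\bar q>\theta$. Choose $a>0$ with $100a<4\pi(\bar q-\theta)$.

Almost surely there is a function $\psi$ with
\[
|q-\bar q+\Delta\psi|\le a,\qquad\psi=o(|z|^2).
\]
To construct it, let $\varrho$ be a smooth radial probability density supported in $\D_1$, and let $k$ be the compactly supported solution of $\Delta k=\varrho-\delta_0$. Put $\psi_R=k(\cdot/R)*(q-\bar q)$. Since $(q-\bar q)(R\,\cdot)\to0$ weakly in $L^\infty$, on $\D_{4R}$ we have uniformly
\[
\psi_R=o(R^2),\qquad\nabla\psi_R=o(R),\qquad q-\bar q+\Delta\psi_R=o(1).
\]
Patch the functions $\psi_{2^jR_0}$ with a dyadic partition of unity, taking $R_0$ to be the least integer that works. Then $4\pi|\psi|\le a|z|^2/4+K_1(f)$, with $K_1$ measurable.

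Trivialize $N$ holomorphically, with metric $e^{-\phi}$, so that $\Delta\phi=4\pi c_1(N)$. In case (a) put $\Gamma=0$. In case (b) let $\Gamma\le0$ be periodic, with $\Delta\Gamma=4\pi(\sum_\Lambda\delta_\lambda-\theta)$. Then
\[
\Psi=\phi+16\log\gamma+4\pi\psi+\Gamma-9a|z|^2\qquad\text{satisfies}\qquad\Delta\Psi\ge50a.
\]

\emph{The normal equation.} We claim that $\db\sigma+A^N\sigma=e^N$ has a solution with
\begin{equation}\label{horm}
\int|\sigma|^2e^{-\Psi-a|z|^2/4}\le C\int|e^N|^2e^{-\Psi+a|z|^2/4}.
\end{equation}
In the trivialization, $A^N\sigma=A_0\bar\sigma$ with $A_0$ bounded. For any measurable $B$ with $|B|\le|A_0|$, the complex linear equation $\db\sigma+B\sigma=e^N$ has a solution satisfying \eqref{horm}. This follows by conjugating with the function $e^\vartheta$ of \eqref{sim} and applying H\"ormander's estimate with weight $\Psi$.

Given a test function $g$, take $B=\bar A_0\bar g/g$, with $B=0$ where $g=0$, and let $\sigma_g$ be the corresponding solution. Then
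\[
\operatorname{Re}\int e^Ng=\operatorname{Re}\int\sigma_g\,(-\db g+\bar A_0\bar g).
\]
The last factor is the real transpose of $\db+A^N$ applied to $g$. Cauchy--Schwarz and the Hahn--Banach theorem prove the claim. We take the solution of least norm, which is linear in $e$.

For $e$ as in (a), the right side of \eqref{horm} is bounded in terms of $K_1$. In the metric of $N$ we obtain
\[
\|\sigma\|_{L^2(2U_z)}\le K\gamma(z)^8e^{-33a|z|^2/8}.
\]

\emph{Lifting.} Let $\xi_0$ be the lift of $\sigma$ to $T^\perp$. Then $D_f\xi_0-e$ is a section of $T$. Schauder estimates on the rescaled disc $2U_z$ bound $\xi_0$ in $C^{1,1/2}(U_z)$, and this section in $C^{1/2}(U_z)$, with a loss of $\gamma^{-5/2}$.

Near a regular point write $D_f\xi_0-e=hf_p$, and solve $\db v_p=h$ on $\D(p,s)$ by a Cauchy integral. Put $\xi=\xi_0-\sum_p\chi_pv_pf_p$. Then $D_f\xi-e$ is a section of $T$ vanishing on each $\D(p,s/2)$. Outside these discs $|f'|$ is comparable to $\gamma$. So $D_f\xi-e=\beta f'$, and the division loses a further factor $\gamma^{-3/2}$. This proves (a).

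For (b), almost surely no point of $\Lambda$ is critical. Take a smooth section $\xi_1$, supported in a small disc which avoids the critical points and $\Lambda\setminus\{0\}$, with the prescribed value $\xi_1^N(0)$ and with $D_f\xi_1(0)=0$. For $e=D_f\xi_1$, the right side of \eqref{horm} is bounded in terms of $K_1$ and $|f'(0)|$. The solution $\sigma$ vanishes on $\Lambda$, where $e^{-\Gamma}$ is not integrable. Subtract its lift $(\xi,\beta)$ from $(\xi_1,0)$.
\end{proof}

\subsection*{Step 2: The nonlinear equation}
Fix a large $K_0$. For a curve $f$, let $\Lambda_n$ be the set of $\lambda\in\Lambda\cap[0,n]^2$ with $K(\lambda\cdot f)\le K_0$. Let $P_n$ be the set of regular critical points in $[0,n]^2$ which lie in a cell $\lambda+[0,\theta^{-1/2})^2$ with $\lambda\in\Lambda_n$. Put
\[
k=2|\Lambda_n|+2\sum_{p\in P_n}(m_p-1).
\]
The contribution of each cell is bounded. So the expectation of $k/n^2$ tends to $2(\theta+r-r_s)$ as $n$ and $K_0$ tend to infinity. Given $D<2c$, we can thus fix $\theta$, $s$ and $K_0$ so that for every large $n$ some $f$ has $k\ge Dn^2$. Take such an $f$, and set
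\[
W(z)=\gamma(z)^4e^{-3a\dist(z,\Lambda_n)^2}.
\]

We define $k$ solutions $w_i$ of $\mathcal Lw=0$, each attached to a point $z_i$. At each $\lambda\in\Lambda_n$ take the two solutions of Lemma~\ref{linear}(b) corresponding to a real orthonormal basis of $N_\lambda$. At each $p\in P_n$ take
\[
(Vf',\db\chi_p\cdot\epsilon(z-p)^{-j}),\qquad V=\chi_p\,\epsilon(z-p)^{-j},\quad1\le j<m_p,\quad\epsilon\in\{1,\sqrt{-1}\}.
\]
All these satisfy $|w_i|_z\le CW(z)e^{-|z-z_i|}$. Let $\xi_i$ be their first components.

Take a periodic smooth partition of unity and assign each of its members to a nearest point of $\Lambda_n$. This gives a uniformly smooth partition $(\varrho_\lambda)_{\lambda\in\Lambda_n}$ with $|z-\lambda|\le\dist(z,\Lambda_n)+C$ on the support of $\varrho_\lambda$. Let $\mathcal R_\lambda$ be the operator of Lemma~\ref{linear}(a) centred at $\lambda$, and put $\mathcal Re=\sum\mathcal R_\lambda(\varrho_\lambda e)$. Then $\mathcal{LR}e=e$, and for $\iota\in\{0,1\}$ and any $z_0$,
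\begin{equation}\label{inverse}
|e|_z\le W^2e^{-\iota|z-z_0|}\quad\Longrightarrow\quad|\mathcal Re|_z\le CWe^{-\iota|z-z_0|}.
\end{equation}
Indeed, $W^2$ decays with exponent $6a$, so $|\varrho_\lambda e|_z\le C\gamma^8e^{-5a|z-\lambda|^2}e^{-\iota|\lambda-z_0|}$. It remains to note that
\[
\sum_{\lambda\in\Lambda_n}e^{-4a|z-\lambda|^2+|z-\lambda|}\le Ce^{-3a\dist(z,\Lambda_n)^2}.
\]

For $g=\exp_f\xi$, the equation $\db_Jg=\beta\partial_Jg$ reads $\mathcal Lw+\mathcal Q(w)=0$ after parallel transport. The term $\mathcal Q$ is a smooth pointwise function of $\beta$ and of the $1$-jets of $f$ and $\xi$, and it vanishes to second order in $w$. Thus for small $w$,
\[
|\mathcal Q(w)|_z\le C|w|_z^2,\qquad|d\mathcal Q(w)w'|_z\le C|w|_z|w'|_z,
\]
and similarly for the second derivative. By \eqref{inverse} with $\iota=0$, the contraction principle in the norm $\sup|w|_z/W(z)$ solves
\[
w_y=\sum y_iw_i-\mathcal R\mathcal Q(w_y)
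\]
for $|y|\le\eps_0$, with $\eps_0$ independent of $n$. The solution is $C^1$ in $y$, has norm $O(|y|)$, and differs from $\sum y_iw_i$ by $O(|y|^2)$. The resulting maps $g_y$ satisfy (ii).

Differentiating gives $\partial_{y_i}w_y=w_i-\mathcal R\,d\mathcal Q(w_y)\partial_{y_i}w_y$. The Neumann series and \eqref{inverse} with $\iota=1$ yield $|\partial_{y_i}w_y|_z\le Ce^{-|z-z_i|}$. So (i) holds, with $\beta_i(y)$ the second component of $\int_0^1(\partial_{y_i}w)_{ty}\,dt$.

For (iii), put $\mathsf e=\sup_Q|\xi_y-vf'|$. Taking normal components at $\Lambda_n$ bounds the parameters attached to $\Lambda_n$ by $C\mathsf e$. Their total contribution to $\xi_y$ is then $O(\mathsf e)$. Group the parameters attached to $p\in P_n$ into complex numbers $y_{p,j}$. On the circle $|z-p|=\tau<s/2$, division by $f'$ gives
\[
\Bigl|\sum_{1\le j<m_p}y_{p,j}(z-p)^{-j}\Bigr|\le\sup_Q|v|+C(\tau)\mathsf e.
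\]
Taking Fourier coefficients, $|y_{p,j}|\le\tau\sup_Q|v|+C(\tau)\mathsf e$. Proposition~\ref{criterion} now shows that
\begin{equation}\label{lowc}
\dim(\M:\C)\ge2c(\mu)\qquad\text{if }c(\mu)>r(\mu).
\end{equation}

\subsection*{Step 3: Moving the branch points}
Now let $\mu\in\E$ be arbitrary and $0<D<2b(\mu)$. Fix a typical curve $f=u\circ h$ as in Lemma~\ref{branch}. For small $s$, its regular branch points have density greater than $D/2$.

At each such point $p\in[0,n]^2$, use a unitary affine coordinate on $\CP^1$ centred at $h(p)$. We may assume that $|h|\le1$ on $\D(p,s)$. For small $y_p\in\C$ put
\[
g_y=u(h+y_p\chi_p),\qquad\beta_y=\frac{y_p\db\chi_p}{h'+y_p\partial\chi_p},\qquad\xi_y=y_p\chi_p\frac{f'}{h'}\qquad\text{on }\D(p,s),
\]
and $g_y=f$ elsewhere. On the support of $\nabla\chi_p$, the function $|h'|\ge|f'|/C$ is uniformly bounded below. So (i) and (ii) hold. On a small circle $|z-p|=\tau$ we have $|h'|\le C\tau$, and therefore
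\[
|y_p|\le C\tau\bigl(|v|+|\xi_y-vf'|/|f'|\bigr).
\]
This gives (iii). Hence
\begin{equation}\label{lowb}
\dim(\M:\C)\ge2b(\mu).
\end{equation}

\subsection*{Step 4: End of the proof}
If $c\le r$, then $\delta(\mu)=b$. If $c>r$, then $\delta(\mu)=c-r+b\le c$. Thus \eqref{lowc} and \eqref{lowb} give $\dim(\M:\C)\ge2\delta^*$. Proposition~\ref{upper} is the opposite inequality.\qed

\section{Proofs of Theorems \ref{plane} and \ref{gromov}}\label{s6}

\begin{proof}[Proof of Theorem \ref{plane}]
For $\mu\in\E$ put $\rho(\mu)=\langle\omega_{\rm FS},[\mu]\rangle$. It is positive by taming, and $c(\mu)=3\rho(\mu)$. Averaging translates of a curve over large discs and decomposing a limit measure, we see that $\rho(\CP^2,J)=\sup_\E\rho(\mu)$. By Theorem~\ref{main}, it suffices to prove
\[
r(\mu)\le2\rho(\mu),
\]
for then $\delta(\mu)\le c(\mu)$ and $c(\mu)>r(\mu)$.

By Fubini's theorem, we can choose a point $P$ such that almost every $f$ omits $P$ and lies in no $J$-line through $P$. The $J$-lines through $P$ are the fibres of a central projection $\pi\colon\CP^2\setminus\{P\}\to\CP^1$, and $\pi\circ f$ is quasiregular \cite{Gro85,Duv04}. So $\pi\circ f=G\circ\varphi$, with $G$ meromorphic and nonconstant, and $\varphi$ a quasiconformal homeomorphism of $\C$ fixing $0$.

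By positivity of intersections, $\pi\circ f$ has local degree at least $m_p$ at $p$. The pullback by $\pi\circ f$ of the normalized area of $\CP^1$ is the average of the counting measures of $f^{-1}(L)$ over the lines $L$ through $P$. By Lemma~\ref{fmt}, its density is at most $\rho(\mu)$.

Put $\Omega_t=\varphi^{-1}(\D_t)$. After rescaling, these domains belong to a compact family of quasidiscs, whose boundaries have zero area. Densities can therefore be computed along them. With $V(t)=\int_1^t|\Omega_x|\,dx/x$, the ramification counting function and the characteristic of $G$ satisfy
\[
N_{\rm ram}(t,G)\ge(r(\mu)+o(1))V(t),\qquad T(t,G)\le(\rho(\mu)+o(1))V(t).
\]
Nevanlinna's Second Main Theorem gives $N_{\rm ram}\le2T+O(\log T+\log t)$ outside a set of finite length. Since $V(t)/\log t\to\infty$, we conclude that $r(\mu)\le2\rho(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gromov}]
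Suppose that $u\colon\CP^1\to X$ is nonconstant. Choose an elliptic function $h$ with a critical value at which $u$ is an immersion, and rescale it so that $u\circ h\in\M$. The invariant measure on this periodic orbit has $b>0$. So the mean dimension is positive.

Suppose now that there is no sphere. Then $b(\mu)=0$ for all $\mu\in\E$, by Lemma~\ref{branch}. By Theorem~\ref{main}, it suffices to show that $K_X\cdot[\mu]=-c(\mu)\ge0$. We use two remarks. First, every compact irreducible $J$-curve $Z$ has geometric genus at least one, so the adjunction inequality gives
\begin{equation}\label{adj}
K_X\cdot Z\ge-Z^2.
\end{equation}
Second, if a typical $f$ lies in $Z$, then it lifts to the normalization, and $[\mu]$ is a nonnegative multiple of $[Z]$.

\smallskip
\emph{The tame case.} A symplectic four-manifold which is rational, ruled or not minimal contains a $J$-holomorphic sphere for every tame $J$ \cite{Gro85,McD90}. So $X$ is none of these. We claim that $K_X$ lies in the closed convex cone generated by the classes of compact $J$-curves.

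If $b^+>1$, then $K_X$ has nonzero Gromov--Taubes invariant \cite{Tau96}. If $b^+=1$, then $K_X^2\ge0$ and $K_X\cdot\omega\ge0$ by \cite{Liu96}, so $K_X$ lies in the closure of the forward cone. In that case large multiples of every integral class in the open forward cone have nonzero Gromov--Taubes invariant \cite[Proposition 4.2 and its proof]{LL01}. By Gromov compactness, a class with nonzero invariant is a nonnegative combination of $J$-curves for every tame $J$. This proves the claim.

If a typical $f$ lies in no compact curve, Lemma~\ref{fmt} now gives $K_X\cdot[\mu]\ge0$. Suppose that it lies in $Z$. If $Z^2\le0$, we use \eqref{adj}. If $Z^2>0$, then $Z$ meets every $J$-curve nonnegatively, and the claim gives $K_X\cdot Z\ge0$.

\smallskip
\emph{The integrable case.} A compact complex surface with even $b_1$ is K\"ahler, hence tame. If $b_1$ is odd, the intersection form is negative definite on real $(1,1)$-classes; see \cite[Chapter IV]{BHPV} for both facts. If a typical $f$ lies in a compact curve, \eqref{adj} therefore concludes.

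Otherwise, the closed positive current $\alpha\mapsto\int(f^*\alpha)(0)\,d\mu(f)$, which represents $[\mu]$, charges no compact curve. By Siu's theorem, the upper level sets of its Lelong numbers are finite. Demailly's regularization theorem \cite{Dem92} then shows that its Bott--Chern class is nef. Thus, for a Gauduchon form $\omega$, this class contains smooth forms $\alpha_\eps\ge-\eps\omega$. The integral $\int\alpha_\eps\wedge\omega$ is independent of $\eps$, so $\int(\alpha_\eps+\eps\omega)^2\ge0$ gives $[\mu]^2\ge0$ in the limit. Hence $[\mu]=0$.
\end{proof}

\end{document}
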